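\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\mm}{{\mathbf m}}
\newcommand{\hh}{\widehat{h}}

\numberwithin{equation}{section}

\begin{document}

\title[Irrationality of canonical heights]{Irrationality of canonical heights
on almost all elliptic curves of analytic rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
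We bound the number of elliptic curves over $\bQ$ having a nontorsion point
whose canonical height is a rational number less than $h$. The bound is a small
power of $h$, and no restriction is placed on the denominator of that rational
number. Using the Birch and Swinnerton-Dyer formula in rank one, we deduce that
the canonical height of every nontorsion point is irrational for $100\%$ of the
curves of analytic rank one. In twist families, such as $y^{2}=x^{3}+tx$, we
obtain a power saving.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over $\bQ$. The {\it canonical height} of
$P \in E(\bQ)$ is
$$
\hh(P)=\frac{1}{2}\lim_{n \to \infty} 4^{-n} h_{\rm Weil}\left(x(2^{n}P)\right).
$$
It is a quadratic form which vanishes exactly on the torsion points, and its
determinant is the regulator in the Birch and Swinnerton-Dyer conjecture.

Much is known about the size of $\hh(P)$. For example, Voutier and Yabuta
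\cite{VY} used its decomposition into local heights to find the optimal form of
Lang's lower bound for the curves $y^{2}=x^{3}+tx$. In such calculations the
non-archimedean terms are rational multiples of logarithms of primes and can be
found exactly, while the archimedean term is an infinite series that can only be
estimated. Our subject is the arithmetic nature of the sum.

\subsection{Irrationality}

\begin{conjecture}
\label{conj}
If $P \in E(\bQ)$ is a nontorsion point, then $\hh(P)$ is transcendental.
\end{conjecture}

This is the elliptic case of a conjecture on canonical heights which goes back
to Silverman (see \cite{Nguyen}). Bertrand \cite{Ber2, Ber3} has studied
transcendence problems of this kind by means of $1$-motives, and he proved that
$p$-adic heights do not vanish on curves with complex multiplication at ordinary
primes \cite{Ber1}. The difficulty is that the archimedean local height involves
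a quadratic expression in periods, as in the four exponentials conjecture. We
know of no earlier result giving even the irrationality of $\hh(P)$ on curves of
rank one.

We prove irrationality for almost all curves of analytic rank one. Say that $E$
is {\it $D$-exceptional} if it has a nontorsion rational point whose canonical
height is algebraic of degree at most $D$. Every $E/\bQ$ has a unique equation
$y^{2}=x^{3}+Ax+B$ with $A,B \in \bZ$ such that no prime satisfies both
$p^{4}|A$ and $p^{6}|B$. We put $H(E)=\max\{4|A|^{3},27B^{2}\}$. The number of
curves with $H(E) \leq H$ has order $H^{5/6}$, and a positive proportion of them
have analytic rank one \cite{BS}.

\begin{theorem}
\label{thm:all}
There is an absolute constant $c>0$ such that only $o\left(H^{5/6}\right)$ curves
of analytic rank one with $H(E) \leq H$ are $H^{c}$-exceptional. In particular,
for $100\%$ of the elliptic curves over $\bQ$ of analytic rank one, every
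nontorsion rational point has irrational canonical height.
\end{theorem}

We also treat the quadratic, quartic and sextic twist families
\begin{equation}
\label{eq:twists}
y^{2}=x^{3}+A_{0}t^{2}x+B_{0}t^{3}, \qquad y^{2}=x^{3}+tx, \qquad y^{2}=x^{3}+t.
\end{equation}
Here $A_{0},B_{0}$ are fixed integers with $4A_{0}^{3}+27B_{0}^{2} \neq 0$, and
the integer $t$ is square-free, fourth-power-free or sixth-power-free,
respectively.

\begin{theorem}
\label{thm:twists}
There is an absolute constant $c>0$ such that the number of $|t| \leq \cX$ for
which the curve has analytic rank one and is $\cX^{c}$-exceptional is
$$
\left\{
\begin{array}{ll}
O_{A_{0},B_{0}}\left(\cX^{1-c}\right) & \mbox{for the quadratic twists,} \\
O\left(\cX^{3/4}\right) & \mbox{for $y^{2}=x^{3}+tx$,} \\
O\left(\cX^{2/3}\right) & \mbox{for $y^{2}=x^{3}+t$.}
\end{array}
\right.
$$
\end{theorem}

By \cite{OA2}, which builds on work of Smith \cite{Smith}, analytic ranks zero
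and one each have density $1/2$ among the quadratic twists of any curve. Also, in
analytic rank one, $L'(E,1)/\Omega_{E}$ is a non-zero rational multiple of the
height of a generator \cite{GZ, Kol}, where $\Omega_{E}$ is the real period. This
gives the following.

\begin{corollary}
{\rm (a)} For $100\%$ of the quadratic twists of any elliptic curve over $\bQ$,
every nontorsion rational point has irrational canonical height. Half of the
twists have such points.

\noindent
{\rm (b)} $L'(E,1)/\Omega_{E}$ is irrational for $100\%$ of the elliptic curves
over $\bQ$ of analytic rank one.
\end{corollary}

\begin{remark}
The proofs of Theorems~\ref{thm:all} and \ref{thm:twists} need an upper bound for
the height of a generator. We take this from the Birch and Swinnerton-Dyer
formula in rank one, established in the recent preprint \cite{OA1}. That is our
only use of \cite{OA1}, and for Heegner twists it can be avoided (see
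Remark~\ref{rem:heegner}).
\end{remark}

\subsection{Counting Algebraic Values}

Both theorems follow from our main estimate, which involves no $L$-functions and
no condition on the rank.

\begin{theorem}
\label{thm:count}
Let $H,h,D \geq 1$ and $\epsilon>0$. Consider the pairs $(E,P)$ such that
$H(E) \leq H$, $P \in E(\bQ)$ is nontorsion, $\hh(P) \leq h$ and $\hh(P)$ is
algebraic of degree at most $D$.

\noindent
{\rm (a)} In each of the families \eqref{eq:twists}, the number of such pairs is
$O\left( h^{1+\epsilon}D^{16}H^{\epsilon} \right)$. The constant depends only on
the family and on $\epsilon$.

\noindent
{\rm (b)} For any $j_{0}>0$, the number of distinct values of $j(E)$ in
$[-j_{0},j_{0}]$ among all such pairs is
$O_{j_{0},\epsilon}\left( h^{5/2+\epsilon}D^{16}H^{\epsilon} \right)$.
\end{theorem}

Bounds polynomial in the logarithmic height are known for algebraic points on
many transcendental sets (see, for example, \cite{Masser, Bin}). They require a
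bound for the height of every coordinate, which here would include the number
$\hh(P)$ itself. To prove irrationality we must allow its numerator and
denominator to be arbitrarily large. In this respect Theorem~\ref{thm:count} is
closer to the Schneider--Lang theorem and Bombieri's extension of it \cite{Bom}.
Those theorems, however, need the derivatives of the function to be algebraic at
the points as well, and that fails here.

Our substitute is a linear differential system of rank five with an invariant
quadratic form (Section~3). Each algebraic value of $\hh$ gives an isotropic
solution with algebraic initial values, and all these solutions are orthogonal to
one fixed transcendental solution. This lets us construct a polynomial which is
small along all of them (Section~4). It must then vanish to high order along each
(Section~5), and a multiplicity estimate limits how often that can happen
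(Section~6). The degree in the five new variables stays fixed while the other
degrees tend to infinity, so the denominators of the values have no effect. This
last device is in the tradition of Siegel's method and of Chudnovsky's graded
Pad\'{e} approximations \cite{Chud}.

\section{Notation}

We handle all the families together and write $E_{t}: y^{2}=x^{3}+Ax+B$. For the
family of all curves, put $t=(A,B)$ and $\delta=1$. For the families
\eqref{eq:twists}, put $\delta=0$. So $t$ has $1+\delta$ coordinates. We call an
integral $t$ {\it reduced} if it satisfies the power-free condition stated in the
introduction. Put $\Delta=-16\left(4A^{3}+27B^{2}\right)$ and
$H_{t}=\max\{4|A|^{3},27|B|^{2}\}$. For reduced $t$, $H_{t} \asymp H(E_{t})$. We
write $\lambda \cdot t$ for the scaling of $t$ which takes $(A,B)$ to
$\left(\lambda^{4}A,\lambda^{6}B\right)$.

The letter $C$ denotes a constant, not always the same. It and all implied
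constants depend only on the family, on $j_{0}$, and on $\epsilon$ where that
appears.

Let $\wp$, $\zeta$ and $\sigma$ be the Weierstrass functions with $g_{2}=-4A$ and
$g_{3}=-4B$, so that $x=\wp(u)$, $y=\wp'(u)/2$ and $du=dx/2y$. Given a primitive
period $\omega$, put $\eta=\zeta(u+\omega)-\zeta(u)$ and
$$
\mu=\eta/\omega, \qquad \theta(u)=\sigma(u)e^{-\mu u^{2}/2}, \qquad
\psi(u)=\zeta(u)-\mu u.
$$
Then $\theta(u+\omega)=-\theta(u)$ and $\psi(u+\omega)=\psi(u)$. For real $t$, we
take $\omega$ to be the least positive real period, and we continue it
analytically to nearby complex $t$.

Let $S$ be the variety of all $(t,X,Y,Z)$ with
$$
\Delta \neq 0, \qquad (X,Y,Z) \neq (0,0,0), \qquad Y^{2}Z=X^{3}+AXZ^{2}+BZ^{3}.
$$
It is smooth and irreducible of dimension $n=3+\delta$, and is covered by
$S_{0}=\{Z \neq 0\}$ and $S_{1}=\{Y \neq 0\}$. On $S_{0}$ we use the functions
$t$, $x=X/Z$, $y=Y/Z$ and $Z$, and we put
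$$
\Lambda=\tfrac{1}{3}\log Z-\log \theta(u).
$$

For integral $t$, call $P \in E_{t}(\bQ)$ {\it good} if it is nontorsion, lies in
the identity component of $E_{t}(\bR)$, and reduces to a non-singular point of
the given equation modulo every prime. Its {\it lift} is the point
$s_{P}=(t,X,Y,Z)$ of $S_{0}$ above it for which $X,Y,Z$ are coprime integers and
$Z>0$.

\begin{lemma}
\label{lem:good}
{\rm (a)} If $P$ is good, then $\hh(P)=\Lambda(s_{P})$, where $0<u<\omega$ and
the logarithms are real.

\noindent
{\rm (b)} If $t$ is reduced, there is a positive integer $k \ll H_{t}^{\epsilon}$
such that $kP$ is good for every nontorsion $P \in E_{t}(\bQ)$.
\end{lemma}

\begin{proof}
(a) The denominator of $x(P)$ is $Z^{2/3}$. So by \cite[Theorem~VI.4.1]{Silv},
the non-archimedean local heights add up to
$\frac{1}{3}\log Z+\frac{1}{12}\log|\Delta|$. By \cite[Theorem~VI.3.2]{Silv}, the
archimedean one is $-\log\theta(u)-\frac{1}{12}\log|\Delta|$.

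(b) Each Tamagawa index is at most $4$ or equals the exponent of $p$ in the
minimal discriminant. Twelve times the product of these exponents is
$\ll H_{t}^{\epsilon}$, and it kills all the component groups, including the real
one. Our equation is minimal outside a fixed finite set of primes, at which it
differs from a minimal one by a bounded scaling. A further bounded multiple makes
the point reduce to the origin at those primes.
\end{proof}

\section{A Differential System}

The vector fields
\begin{align*}
\partial_{0} &= 4A\partial_{A}+6B\partial_{B}+2x\partial_{x}+3y\partial_{y}, \\
\partial_{1} &= 2y\partial_{x}+\left(3x^{2}+A\right)\partial_{y}, \\
\partial_{2} &= 6B\partial_{A}-\tfrac{4}{3}A^{2}\partial_{B}
 +\left(2x^{2}+\tfrac{4}{3}A\right)\partial_{x}+3xy\partial_{y}, \\
\partial_{3} &= Z\partial_{Z}
\end{align*}
form a basis of each tangent space of $S_{0}$. When $\delta=0$, we omit
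$\partial_{2}$ throughout, and $\partial_{0}$ acts on $t$ as the generator of the
scaling. The homogeneity of $\sigma$ and Weierstrass's equation \cite{Wei}
$$
\left(6B\partial_{A}-\tfrac{4}{3}A^{2}\partial_{B}\right)\sigma
=\tfrac{1}{2}\sigma_{uu}-\tfrac{1}{6}Au^{2}\sigma
$$
show that $\partial_{0}$, $\partial_{1}$ and $\partial_{2}$ send
$(u,\zeta,\log\sigma)$ to
\begin{equation}
\label{eq:action}
(-u,\zeta,-1), \quad (1,-x,\zeta), \quad
\left(-\zeta,\ -y-\tfrac{1}{3}Au,\ -\tfrac{1}{2}(\zeta^{2}+x)-\tfrac{1}{6}Au^{2}\right),
\end{equation}
respectively. Put $\kappa=\frac{2}{3}\log Z-2\log\sigma+u\zeta$. Then
\begin{equation}
\label{eq:forms}
d\binom{u}{\zeta}=M\binom{u}{\zeta}+\binom{\alpha}{\beta}, \qquad
d\kappa=\gamma+u\beta-\zeta\alpha,
\end{equation}
where $M$, $\alpha$, $\beta$ and $\gamma$ are the regular $1$-forms on $S_{0}$,
defined over $\bQ$, with the following values.
$$
\begin{array}{|c|c|c|c|c|}
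\hline
 & \partial_{0} & \partial_{1} & \partial_{2} & \partial_{3} \\ \hline
M & \begin{pmatrix} -1&0\\0&1 \end{pmatrix} & 0 &
\begin{pmatrix} 0&-1\\-A/3&0 \end{pmatrix} & 0 \\ \hline
(\alpha,\beta,\gamma) & (0,0,2) & (1,-x,0) & (0,-y,x) & (0,0,2/3) \\ \hline
\end{array}
$$
The matrix $\Omega$ of periods and quasi-periods satisfies $d\Omega=M\Omega$. We
multiply it by a constant so that its determinant is $1$.

Our system, for a vector $f=(a,b,c,a',b')$, is
\begin{equation}
\label{eq:system}
\begin{gathered}
d\binom{a}{b}=M\binom{a}{b}, \qquad dc=a\beta-b\alpha, \\
d\binom{a'}{b'}=M\binom{a'}{b'}+\gamma\binom{a}{b}-2c\binom{\alpha}{\beta}.
\end{gathered}
\end{equation}
For $\nu \in \bC^{3}$, write $c_{\nu}=a\nu_{2}-b\nu_{1}$ and
$$
U(\nu)f=\left(a,\ b,\ c+c_{\nu},\ a'+\nu_{3}a-(2c+c_{\nu})\nu_{1},\
b'+\nu_{3}b-(2c+c_{\nu})\nu_{2}\right).
$$
These maps form a Heisenberg group $U$, with
$$
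U(\nu)U(\nu')=U\left(\nu_{1}+\nu_{1}',\ \nu_{2}+\nu_{2}',\
\nu_{3}+\nu_{3}'+\nu_{2}\nu_{1}'-\nu_{1}\nu_{2}'\right).
$$
Let ${\rm SL}_{2}$ act on $(a,b)$ and on $(a',b')$, fixing $c$. The group
$J=U \rtimes {\rm SL}_{2}$ preserves the form $q(f)=c^{2}+ab'-ba'$. Put
$$
Q=\left\{
\begin{array}{ll}
\{f: q(f)=0,\ (a,b) \neq (0,0)\} & \mbox{if $\delta=1$,} \\
\{f: q(f)=0,\ a=0,\ b \neq 0\} & \mbox{if $\delta=0$.}
\end{array}
\right.
$$
This is a smooth irreducible cone of dimension $n$. The orbits of $U$ on $Q$ are
the surfaces on which $(a,b)$ is constant, and the orbits of the centre of $U$
are lines in these surfaces. So $J$ is transitive on $Q$ if $\delta=1$, and $U$
together with the scalars is transitive if $\delta=0$.

\begin{lemma}
\label{lem:system}
{\rm (a)} $U(u,\zeta,\kappa)\Omega$ is a fundamental matrix of
\eqref{eq:system}. A solution with one value in $Q$ has all its values in $Q$.

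\noindent
{\rm (b)} Put $r=-x^{2}/y=-X^{2}/(YZ)$. Then $f^{(1)}=U(0,-r,0)f$ satisfies a
system of the shape \eqref{eq:system}, with the same $M$, whose forms are defined
over $\bQ$ and regular on $S_{1}$. In particular, $Z^{2}f$ has no singularity
along $Z=0$.

\noindent
{\rm (c)} Let $P$ be good and let $f_{P}$ be the solution with
$$
f_{P}(s_{P})=\left(0,1,0,0,2\hh(P)\right).
$$
Then the coordinates of $f_{P}$ satisfy identically
\begin{equation}
\label{eq:incidence}
\begin{aligned}
b' &= 2\Lambda(b-\mu a)+\mu a'-2\psi c+\psi^{2}a, \\
(c-\psi a)^{2} &= (b-\mu a)(a'-2\Lambda a).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
(a) Differentiate, using \eqref{eq:forms} and the fact that $M$ has trace zero.
The fundamental matrix lies in $J$, so $q$ is constant on solutions. If
$\delta=0$, then $M$ is diagonal, so the condition $a=0$ is preserved too.

(b) The new fundamental matrix is $U(u,\zeta-r,\kappa-ru)\Omega$. The only pole
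of $r$ on $S_{1}$ is along $Z=0$, where we may take $u=0$. There $\zeta-r$ is
holomorphic, and so is
$\kappa-ru=\frac{2}{3}\log\left(Z/\sigma^{3}\right)+u(\zeta-r)$. Hence the new
forms, which are rational over $\bQ$, have no poles on $S_{1}$. The entries of
$U(0,r,0)$ have degree at most $2$ in $r$, and $Zr=-X^{2}/Y$.

(c) Since $\kappa-u\psi=2\Lambda$, one solution of \eqref{eq:system} is
$$
f^{*}=U(u,\zeta,\kappa)(\omega,\eta,0,0,0)
=\omega\left(1,\ \mu,\ \psi,\ 2\Lambda,\ 2\Lambda\mu-\psi^{2}\right).
$$
The first equation in \eqref{eq:incidence} says that $f_{P}$ is orthogonal to
$f^{*}$ with respect to $q$. It holds at $s_{P}$ by Lemma~\ref{lem:good}(a), and
the pairing of two solutions is constant. Substituting it into $q(f_{P})=0$ gives
the second.
\end{proof}

Let $\Sigma \subseteq S_{0}$ be an irreducible closed subvariety over $\bC$.
Continuation of solutions around the loops in a smooth dense open subset of
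$\Sigma$ gives a subgroup of $J$. Let $G_{\Sigma}$ be its Zariski closure. The
next lemma is a case of known results on the monodromy of $1$-motives
\cite{Andre2}; we include the short proof.

\begin{lemma}
\label{lem:monodromy}
{\rm (a)} If $\Sigma$ is a curve on which only $Z$ varies, then $G_{\Sigma}$ is
the centre of $U$.

\noindent
{\rm (b)} If $j(E_{t})$ is constant on $\Sigma$, but the isomorphism class of the
pair $(E_{t},(x,y))$ is not, then $G_{\Sigma} \supseteq U$.

\noindent
{\rm (c)} If $j(E_{t})$ is not constant on $\Sigma$, and $(x,y)$ is nontorsion at
some point of $\Sigma$, then $G_{\Sigma}=J$.
\end{lemma}

\begin{proof}
(a) A loop around $Z=0$ adds $4\pi i/3$ to $\kappa$.

(b) On a finite \'{e}tale cover the curve becomes constant, and $(x,y)$ gives a
dominant map to it. The image of the fundamental group under this map has finite
index. So $G_{\Sigma}$ contains elements $U(\omega',\eta',*)$ with $\omega'$
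running through a sublattice of finite index in the period lattice. By Legendre's
relation the vectors $(\omega',\eta')$ span $\bC^{2}$, and commutators give the
centre.

(c) The monodromy of the periods has finite index in ${\rm SL}_{2}(\bZ)$, so
$G_{\Sigma}$ maps onto ${\rm SL}_{2}$. Its image in
$\bC^{2} \rtimes {\rm SL}_{2}$ is therefore either the whole group, in which case
commutators finish the proof, or a copy of ${\rm SL}_{2}$. In the second case,
the affine action of the monodromy on the expressions
$u+k_{1}\omega_{1}+k_{2}\omega_{2}$, with $(k_{1},k_{2}) \in \bC^{2}$, has a
unique fixed point. The action is integral, so this point is rational. Hence a
non-zero multiple of $(x,y)$ has a single-valued elliptic logarithm, and so it is
divisible by every integer in $E_{t}(\bC(\Sigma))$. This group is finitely
generated, by the Lang--N\'{e}ron theorem. Thus $(x,y)$ is torsion on all of
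$\Sigma$, contrary to the hypothesis.
\end{proof}

\section{Archimedean Estimates}

Fix $H,h,D \geq 1$, put $\ell=\log(3HhD)$, and assume that $\ell \leq h$. We
consider good points $P \in E_{t}(\bQ)$ such that $H_{t} \leq H$,
$|j(E_{t})| \leq j_{0}$, and $\hh(P) \leq h$ is algebraic of degree at most $D$.

Write $t=\lambda \cdot t'$, where $\lambda$ is a power of $2$ and
$1 \leq H_{t'}<2^{12}$. Then $t'$ lies in a fixed compact set of real parameters
with $\Delta \neq 0$. Cover this set by finitely many polydiscs
$|t'-t_{0}| \leq \rho$ with real centres, such that $\Delta \neq 0$ for
$|t'-t_{0}| \leq 4\rho$. A {\it cluster} is a finite set of our points having the
same $\lambda$ and the same polydisc. There are $O(\ell)$ choices for these data.
We fix a cluster until the end of Section~6.

Let $N$ be a positive integer and let $\cM$ be the set of monomials of degree $N$
in $a,b,c,a',b'$ which have degree at most $1$ in $c$, and which do not involve
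$a$ if $\delta=0$. They are a basis for the forms of degree $N$ on $Q$, and
$\#\cM \asymp N^{2+\delta}$. Let $T$ be an integer. {\it It is always taken to be
sufficiently large in terms of all other data, including the cluster and $N$.}
Put
$$
K=\lfloor T/20 \rfloor, \qquad L=\lfloor \ell T/(20h) \rfloor.
$$
Our auxiliary functions on $S_{0} \times Q$ have the form
\begin{equation}
\label{eq:F}
F=Z^{4N}\sum_{\mm \in \cM}F_{\mm}(t,X,Z)\,\mm(f),
\end{equation}
where the $F_{\mm}$ are polynomials with integer coefficients, of degree at most
$K$ in $t$ and at most $L$ in $(X,Z)$. If they are not all zero, then $F \neq 0$.
Let $\varphi_{P}$ be the germ at $s_{P}$ of the function $F(s,f_{P}(s))$.

We shall expand $\varphi_{P}$ in different coordinates at different places, so we
need a coefficient that does not depend on this choice. Call local coordinates
$(t-t(s_{P}),z,z')$ at $s_{P}$ {\it adapted} if $z$ depends only on $(t,x,y)$,
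and if $\partial_{1}z=\partial_{3}z'=1$ at $s_{P}$. Among the terms of lowest
total degree in $\varphi_{P}$, take those of highest degree in $z'$, then those
of highest degree in $z$, and then the one of highest degree in the first
coordinate of $t$. A change of adapted coordinates has unipotent triangular
linear part, so it does not alter the coefficient, $\Theta_{P}$, of this term.
Taking $z=(x-x(P))/(2y(P))$ and $z'=Z/Z(s_{P})-1$ shows that
$\Theta_{P} \in \bQ(\hh(P))$.

\begin{lemma}
\label{lem:arch}
There is a constant $C_{0} \geq 40$ with the following property. If
$R \geq \ell$ and $N \geq C_{0}h^{3/2}R^{5}$, then there is a non-zero $F$ as in
\eqref{eq:F} such that, whenever $P$ is in the cluster and $\varphi_{P}$ has
order less than $T$,

\noindent
{\rm (a)} $|\Theta_{P}| \leq e^{-RT+C\ell T}$, and

\noindent
{\rm (b)} every conjugate of $\Theta_{P}$ has absolute value at most
$e^{C\ell T}$.
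\end{lemma}

\begin{proof}
We use the box principle to make an analytic function small, as in \cite{Wald}.
Take coordinates $(t',v,\Lambda)$, where $u=v\omega$ and
$$
(X,Y,Z)=e^{3\Lambda}\theta(u)^{3}\cdot(x,y,1).
$$
This defines a holomorphic map to $S$, including where $\theta=0$, and it has
period $2$ in $v$.

Use the first equation in \eqref{eq:incidence} to eliminate $b'$, and the second
to lower the degree in $c$. This gives
\begin{equation}
\label{eq:reduce}
\varphi_{P}=\sum_{\mm \in \cM'}G_{\mm}\cdot\mm\left(Z^{2}f_{P}\right),
\end{equation}
where $\cM'$ consists of the $O\left(N^{1+\delta}\right)$ monomials in $\cM$ that
do not involve $b'$. The functions $G_{\mm}$ {\it do not depend on $P$}. Each is
a linear combination of the polynomials in \eqref{eq:F}, whose coefficients are
$Z^{2N}$ times polynomials in $\mu,\psi,\Lambda$. If $\psi,c,b'$ are given
weights $1,1,2$, and the other letters weight $0$, then neither substitution
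raises the weight. So these polynomials have degree at most $2N$ in $\psi$. As
$Z\psi$ is holomorphic, the coefficients are holomorphic. They have period $2$ in
$v$ and are independent of $T$.

Suppose that the integer coefficients of $F$ are at most $e^{\ell T}$ in absolute
value. The entire functions $\theta$ and $\theta^{3}\wp$ of $v$ are bounded by
$\exp\left(C+C|v|^{2}\right)$, and hence, by periodicity, by
$\exp\left(C+C|{\rm Im}\,v|^{2}\right)$. So on the region
$$
|t'-t_{0}| \leq 4\rho, \qquad |{\rm Im}\,v| \leq 2\sqrt{h}, \qquad |\Lambda| \leq 4h
$$
we have $|X|,|Z| \leq e^{Ch}$ and $|t| \leq e^{C\ell}$. Therefore
$|G_{\mm}| \leq e^{C\ell T}$ there. Expand
$$
G_{\mm}=\sum_{I,j,k}g_{\mm,I,j,k}\left(\frac{t'-t_{0}}{4\rho}\right)^{I}
\left(\frac{\Lambda}{4h}\right)^{j}e^{\pi ikv}.
$$
By Cauchy's inequalities, on the smaller region
\begin{equation}
\label{eq:region}
|t'-t_{0}| \leq 2\rho, \qquad |{\rm Im}\,v| \leq 1, \qquad |\Lambda| \leq 2h,
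\end{equation}
each term is at most $e^{C\ell T}2^{-|I|-j}e^{-\pi|k|\sqrt{h}}$. The terms with
$|I|+j+|k|\sqrt{h}>CRT$ thus contribute at most $e^{-2RT}$. The number of
remaining terms, over all $\mm$, is
$$
n_{1} \ll N^{1+\delta}(RT)^{3+\delta}h^{-1/2}.
$$
For each of them, $g_{\mm,I,j,k}e^{\pi|k|}$ is a linear form in the coefficients
of $F$, of absolute value at most $e^{C\ell T}$. The number of coefficients is
$$
n_{2} \gg T^{1+\delta}(\ell T/h)^{2}N^{2+\delta}.
$$
Let the coefficients range over the integers in $\left[0,e^{\ell T}\right]$. If
$n_{2}\ell T>Cn_{1}RT$, then two choices give values within $e^{-2RT}$ of each
other for all $n_{1}$ forms. Our assumption on $N$ ensures this inequality. The
difference of the two choices is a non-zero $F$ with $|G_{\mm}| \leq e^{-RT}$ on
\eqref{eq:region} for every $\mm$.

(a) By Lemma~\ref{lem:good}(a), the polydisc with radii $(\rho,1,1)$ about
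$s_{P}$ lies in \eqref{eq:region}. On it $Z^{2}f_{P}$ is holomorphic, by
Lemma~\ref{lem:system}(b), and is bounded independently of $T$. Now apply
Cauchy's inequalities to \eqref{eq:reduce}. Rescaling $(t',v,\Lambda)$ to adapted
coordinates changes a coefficient of order less than $T$ by a factor of at most
$e^{C\ell T}$.

(b) A conjugate of $\Theta_{P}$ is obtained by replacing $\hh(P)$ by one of its
conjugates in the initial value of $f_{P}$. The resulting solution $f$ still has
$Z^{2}f$ holomorphic on the polydisc. Apply Cauchy's inequalities to \eqref{eq:F}
directly.
\end{proof}

\section{Non-archimedean Estimates}

\begin{lemma}
\label{lem:nonarch}
Let $F$ be as in \eqref{eq:F} and let $P$ be in the cluster. If $\varphi_{P}$ has
order less than $T$, then there is a positive integer $m_{P}$ such that
$m_{P}\Theta_{P}$ is an algebraic integer and
$$
\log m_{P} \leq CT(\ell+\log N).
$$
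\end{lemma}

\begin{proof}
Let $p$ be a prime. If $p \nmid Z(s_{P})$, we work on $S_{0}$ with
$z'=Z/Z(s_{P})-1$. Since $P$ is good, one of $2y$ and $3x^{2}+A$ is a $p$-adic
unit at $P$, and we take $z=x-x(P)$ or $z=y-y(P)$ accordingly. If $p|Z(s_{P})$,
then $Y(s_{P})$ is a unit, and we work on $S_{1}$ with $z=X/Y-(X/Y)(s_{P})$ and
$z'=Y/Y(s_{P})-1$. In each case the coordinates become adapted when $z$ is
multiplied by a $p$-adic unit. By Hensel's lemma, $X,Y,Z$ lie in
$$
\mathcal{O}=\bZ_{p}[[t-t(s_{P}),z,z']],
$$
and so does $1/Z$ or $1/Y$, respectively.

Let $\Phi$ be the fundamental matrix of the system for $f$, or for $f^{(1)}$,
respectively, which is the identity at $s_{P}$. Then $Z^{2}f_{P}$ is the product
of a matrix over $\mathcal{O}$, the matrix $\Phi$, and an initial vector. These
initial vectors have a common denominator, for all $p$, which is independent of
$T$. So it suffices to bound the denominators, up to order $T$, of a product of
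$N$ entries of $\Phi$.

The forms in the two systems are regular and defined over $\bQ$. Hence there are
fixed integers $m_{0}$ and $k_{0}$, with $6|m_{0}$, such that their coefficients
lie in $m_{0}^{-1}\Delta^{-k_{0}}\mathcal{O}$ for every $p$. Write $\Delta_{P}$
for $\Delta(s_{P})$.

\noindent
$\bullet$ $p \mid m_{0}\Delta_{P}$

The terms of degree $i$ in the forms have absolute value at most
$\left|m_{0}\Delta_{P}^{k_{0}+i}\right|_{p}^{-1}$. Solve the system one degree at
a time, using Euler's identity for homogeneous polynomials. This shows that the
terms of degree $i$ in $\Phi$ have absolute value at most
$$
\left|i!\right|_{p}^{-1}\left|m_{0}\Delta_{P}^{k_{0}+1}\right|_{p}^{-i}
\leq \left|p\,m_{0}\Delta_{P}^{k_{0}+1}\right|_{p}^{-i}.
$$
The last bound also holds for products. So these primes contribute at most
$C\ell T$ to $\log m_{P}$.

\noindent
$\bullet$ $p \nmid m_{0}\Delta_{P}$

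Here we use standard arguments on $G$-functions (compare \cite{Andre1, Ked}).
Let $d_{i}$ be the least common multiple of the positive integers up to $i$. Say
that a series has {\it class $k$} if its terms of degree $i$ have coefficients in
$d_{2i}^{-k}\bZ_{p}$. Classes add under multiplication, and integrating a closed
form raises the class by one.

We claim that $\Omega_{1}=\Omega\,\Omega(s_{P})^{-1}$ has class $1$. The rows of
$\Omega$ are, up to constants, the periods of $dx/y$ and $x\,dx/y$. A divided
derivative of order $i \geq 1$ of either form with respect to $(A,B)$ is a
$\bZ[1/2]$-multiple of a form $\phi=x^{k}dx/y^{2i+1}$ with $k \leq i+1$. Up to
units, the coordinates of $\phi$ in de Rham cohomology are its cup products with
$dx/y$ and $x\,dx/y$. Each of these is a sum of residues of $\phi$ times a local
primitive. There is no residue at infinity, where $\phi$ vanishes. At the three
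points with $y=0$, the function $x$ is a $p$-integral series in $y$, and $\phi$
has a pole of order at most $2i$. So the residues become integral on multiplying
by $d_{2i}$. This proves the claim, and it persists when $A$ and $B$ are replaced
by integer polynomials in $t$.

As $\det\Omega_{1}=1$, the inverse of $\Omega_{1}$ has class $1$ too. In each
column of $\Phi$, therefore, $a$ and $b$ have class $1$ and $c$ has class $2$. By
variation of constants, $a'$ and $b'$ have class $5$. If $N$ degrees add up to at
most $T$, then the $j$-th largest is at most $T/j$. So for all these primes
together, a common denominator is
$$
\prod_{j=1}^{N}d_{2T/j}^{5} \leq \exp\left(CT(1+\log N)\right). \qedhere
$$
\end{proof}

\section{Multiplicity Estimates}

Put $W=S_{0} \times Q$. The graphs of the solutions of \eqref{eq:system} are the
leaves of a foliation of $W$, and we use $\partial_{j}$ also for the lifts of our
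vector fields to these leaves.

We want to apply B\'{e}zout's theorem to derivatives of $F$. The $\partial_{j}$
have poles along $Z=0$, so applying them $T$ times would raise the degree along
the elliptic curve from about $L$ to about $T$. To avoid this loss, we pass to
the universal vector extension. Let $\widetilde{W}=W \times \bA^{1}$, with new
coordinate $\xi$, and put
\begin{align*}
\nabla_{0} &= \partial_{0}+\xi\partial_{\xi}, \qquad
\nabla_{1} = \partial_{1}+3\xi\partial_{3}-x\partial_{\xi}, \qquad
\nabla_{3} = \partial_{3}, \\
\nabla_{2} &= \partial_{2}+\xi\partial_{1}+\tfrac{3}{2}\left(\xi^{2}-x\right)\partial_{3}
-(y+x\xi)\partial_{\xi}.
\end{align*}
Let $\cR$ be the ring of polynomial functions of $t,x,y,\xi,Z,f$ on
$\widetilde{W}$ which are regular along $Z=0$ when $\xi-r$ and $f^{(1)}$ are used
as coordinates in place of $\xi$ and $f$. It contains $t$, $X$, $Y$, $Z$, $Z\xi$
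and the entries of $Z^{2}f$. Let $\cR(T',L',N')$ be the subspace given by
polynomials of degree at most $T'$ in $(t,x,y,\xi)$, at most $L'$ in $Z$ and at
most $N'$ in $f$.

\begin{lemma}
\label{lem:bezout}
{\rm (a)} Each $\nabla_{j}$ maps $\cR(T',L',N')$ into $\cR(T'+C,L',N')$.

\noindent
{\rm (b)} Let $\cH=\cR(CT,CL,N)$. Any $2n+1$ elements of $\cH$ have
$O\left(T^{2+\delta}L^{2}N^{3+\delta}\right)$ isolated common zeros on
$\widetilde{W}$, counted with multiplicity.
\end{lemma}

\begin{proof}
(a) The bound on the degrees is clear. Near $Z=0$, use the coordinates $t$, $u$,
$\log\left(Z/\sigma^{3}\right)$ and $\chi=\xi-\zeta$. By \eqref{eq:action},
$\nabla_{0},\nabla_{1},\nabla_{2},\nabla_{3}$ send the last three of these to
$$
(-u,3,\chi), \quad (1,3\chi,0), \quad
\left(\chi,\ \tfrac{3}{2}\chi^{2}+\tfrac{1}{2}Au^{2},\ \tfrac{1}{3}Au\right), \quad (0,1,0),
$$
respectively. So the $\nabla_{j}$ are holomorphic there. By
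Lemma~\ref{lem:system}(b), so is their action on $f^{(1)}$.

(b) We first show that, for $T' \geq 1$ and $1 \leq N' \leq L'$,
\begin{equation}
\label{eq:dim}
\dim\cR(T',L',N') \ll T'^{\,2+\delta}L'^{\,2}N'^{\,3+\delta}.
\end{equation}
The ring $\cR$ is graded by the degrees in $Z$ and in $f$. Write a homogeneous
element as $Z^{k}\sum g_{i,\mm}(t,x,y)\xi^{i}\mm(f)$, with $\mm$ running through
a monomial basis of forms on $Q$ and with $g_{i,\mm}$ of degree at most $1$ in
$y$. At the origin of $E_{t}$, the entries of $U(0,-r,0)$ have poles of order at
most $2$, and $Z$ has a zero of order $3$. So for the largest $i$ that occurs,
each $g_{i,\mm}$ has a pole of order at most $3k+2N' \leq 5L'$ there. Its degree
in $t$ is $O(T')$, so it lies in a space of dimension
$O\left(T'^{\,1+\delta}L'\right)$. Filtering by the degree in $\xi$, and summing
over $i$, $k$ and $\mm$, gives \eqref{eq:dim}.

Now $\widetilde{W}$ is smooth and irreducible of dimension $2n+1$. If
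$g=(g_{1},\ldots,g_{2n+1})$ has an isolated zero, then it is a dominant map, and
the number in question is at most $\deg g$. Since $\cH$ contains $1$ and
generates the function field, some power $\cH^{k_{1}}$ contains a basis of that
field over $\bC(g)$. Hence
$$
\binom{k+2n+1}{2n+1}\deg g \leq \dim\cH^{k+k_{1}}
\ll (k+k_{1})^{2n+1}T^{2+\delta}L^{2}N^{3+\delta},
$$
by \eqref{eq:dim}. Let $k \rightarrow \infty$.
\end{proof}

Call a set of good points {\it separated} if the $j$-invariants of their curves
are distinct (when $\delta=1$), or if the pairs $(E_{t},P)$ are pairwise
non-isomorphic over $\bC$ (when $\delta=0$). The next proof follows the pattern
of Philippon's zero estimate \cite{Phil} and Faltings's product theorem
\cite{Falt}.

\begin{lemma}
\label{lem:mult}
Suppose that the cluster is separated, that $N \geq 40h$, and that $F \neq 0$ is
as in \eqref{eq:F}. If $\varphi_{P}$ has order at least $T$ for every $P$ in the
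cluster, then the cluster has $O\left((\ell/h)^{2}N^{2+\delta}\right)$ points.
\end{lemma}

\begin{proof}
Note that $N \leq L$ and $LN \geq T$. Put $\tau=\lfloor T/9 \rfloor$, so that
$K+L<\tau$.

\noindent
$\bullet$ Step~1. {\it Choice of components.}

Let $W_{k}$ be the closed set of points of $W$ at which $F$ has order at least
$k$ along the leaf. It is stable under scaling of $f$. The point
$w_{P}=(s_{P},f_{P}(s_{P}))$ lies in each of the proper subsets
$W_{\tau} \supseteq W_{2\tau} \supseteq \cdots \supseteq W_{9\tau}$. As
$\dim W \leq 8$, two consecutive ones have the same dimension at $w_{P}$. So for
some $k \in \{\tau,\ldots,8\tau\}$, the sets $W_{k}$ and $W_{k+\tau}$ have a
common irreducible component $V_{P}$ through $w_{P}$.

Let $\Sigma_{P}$ be the closure of the image of $V_{P}$ in $S_{0}$. Let $e_{0}$
be the dimension of its image in the $t$-space, and put
$$
e_{1}=\dim\Sigma_{P}-e_{0}, \qquad e_{2}=\dim V_{P}-\dim\Sigma_{P}.
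$$
At a general point of $V_{P}$, let $n-e$ be the dimension of the intersection of
the tangent spaces of $V_{P}$ and of the leaf. This intersection injects into the
tangent space of $\Sigma_{P}$, so
\begin{equation}
\label{eq:e}
e \geq n-e_{0}-e_{1}.
\end{equation}
Choose a transcendence basis of $\bC(V_{P})$ consisting of $e_{0}$ coordinates of
$t$, then $e_{1}$ of the functions $X,Z$, and then $e_{2}$ entries of $Z^{2}f$.
The {\it type} of $V_{P}$ consists of this choice, $k$ and $e$. The number of
types is bounded.

\noindent
$\bullet$ Step~2. {\it If there are $m$ distinct components $V_{P}$ of one type,
then}
\begin{equation}
\label{eq:main}
m\,T^{e+e_{0}+1}L^{e_{1}}N^{e_{2}} \ll T^{2+\delta}L^{2}N^{3+\delta}.
\end{equation}

Let $\cI$ be the span of the functions obtained by applying fewer than $k$ of the
operators $\nabla_{j}$ to $F$. By Lemma~\ref{lem:bezout}(a), $\cI \subseteq \cH$.
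Modulo $\partial_{\xi}$, the $\nabla_{j}$ form a basis of the tangent space to
the leaf, and $F$ does not involve $\xi$. So the common zero set of $\cI$ is
$W_{k} \times \bA^{1}$. Moreover, at every point of $W_{k+\tau} \times \bA^{1}$,
each element of $\cI$ has order at least $\tau$ along the leaf, with $\xi$ held
fixed.

Take $2n-\dim V_{P}$ general elements of $\cI$. Each
$\widetilde{V}=V_{P} \times \bA^{1}$ is a component of their common zero set. To
these equations add, for each member of the transcendence basis, a general
polynomial in that member. Its degree is to be $T$ for a coordinate of $t$, $L$
for $X$ or $Z$, and $N$ for an entry of $Z^{2}f$. Finally add $\nabla_{1}^{T}Z$
minus a general constant. This last function is a polynomial in $\xi$ with
leading term $3^{T}Z\xi^{T}$.

We now have $2n+1$ elements of $\cH$. On each $\widetilde{V}$, the added
equations have at least $T^{e_{0}+1}L^{e_{1}}N^{e_{2}}$ solutions. These are
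general points of $\widetilde{V}$, so they are isolated zeros of the whole
system, and the added functions are local coordinates on $\widetilde{V}$ at each
of them.

At such a point, choose $e$ local coordinate vector fields on $S_{0}$ whose lifts
to the leaves are independent modulo the tangent space of $\widetilde{V}$. The
lifts commute, and their flows sweep out an embedded germ
$\widetilde{V} \times \bC^{e}$, with coordinates $y_{1},\ldots,y_{e}$ on the
second factor. On this germ the elements of $\cI$ lie in
$(y_{1},\ldots,y_{e})^{\tau}$. So the local ring of the intersection maps onto
$\bC[y_{1},\ldots,y_{e}]/(y_{1},\ldots,y_{e})^{\tau}$, and the multiplicity is
$\gg T^{e}$. Lemma~\ref{lem:bezout}(b) now gives \eqref{eq:main}.

\noindent
$\bullet$ Step~3. {\it The components are stable under monodromy.}

As $T \rightarrow \infty$ with the other data fixed, the right-hand side of
\eqref{eq:main} grows like $T^{n+1}$ and the left-hand side like
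$T^{e+e_{0}+e_{1}+1}$. So equality holds in \eqref{eq:e}. This means that the
lifts of vector fields on the smooth part of $\Sigma_{P}$ are tangent to $V_{P}$.
Hence continuation of solutions along that smooth part preserves $V_{P}$. A
general fibre of $V_{P}$ over $\Sigma_{P}$ is thus a closed cone in $Q$, of
dimension $e_{2}$, which is stable under $G_{\Sigma_{P}}$.

Apply Lemma~\ref{lem:monodromy}(a) or (b) to a component of a general fibre of
$\Sigma_{P}$ over the $t$-space. If $e_{1}=1$, the cone is stable under the
centre of $U$. If $e_{1}=2$, it is stable under $U$. By the description of the
orbits in Section~3, in all cases
\begin{equation}
\label{eq:e2}
e_{2} \geq e_{1}+1.
\end{equation}

\noindent
$\bullet$ Step~4. {\it Distinct points give distinct components.}

Suppose that $V_{P}=V_{P'}$ with $P \neq P'$. Then $\Sigma_{P}$ contains both
$s_{P}$ and $s_{P'}$. Since the cluster is separated,
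Lemma~\ref{lem:monodromy}(c) applies if $\delta=1$, and
Lemma~\ref{lem:monodromy}(b) applies if $\delta=0$. In either case
$G_{\Sigma_{P}}$ and the scalars act transitively on $Q$, so
$V_{P}=\Sigma_{P} \times Q$. Thus $F$ has order at least $\tau$ along every leaf
above $s_{P}$. The fundamental matrix acts invertibly on the forms of degree $N$
on $Q$, so every $F_{\mm}$ has order at least $\tau$ at $s_{P}$. But $(t,X,Z)$
are local coordinates there, because $y(P) \neq 0$, and
$\deg F_{\mm} \leq K+L<\tau$. Hence $F=0$, a contradiction.

Finally, \eqref{eq:e2} and $LN \geq T$ show that the left-hand side of
\eqref{eq:main} is at least $mT^{n+1}N$. So $m \ll (L/T)^{2}N^{2+\delta}$ for
each type, and the lemma follows from Step~4.
\end{proof}

\section{Proof of Theorem~\ref{thm:count}}

First consider a separated cluster. Put
$$
R=C_{1}D\ell, \qquad N=\left\lceil C_{0}h^{3/2}R^{5} \right\rceil,
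$$
where $C_{1}$ is a large constant, and take $F$ from Lemma~\ref{lem:arch}. If
some $\varphi_{P}$ had order less than $T$, then $m_{P}\Theta_{P}$ would be a
non-zero algebraic integer of degree at most $D$. Taking its norm and using
Lemmas~\ref{lem:arch} and \ref{lem:nonarch}, we would get
$$
0 \leq -RT+CDT(\ell+\log N) \leq DT\left(-C_{1}\ell+C\ell+C\log C_{1}\right).
$$
This is false if $C_{1}$ is large enough. So Lemma~\ref{lem:mult} applies, and
the number of points in the cluster is
$$
\ll (\ell/h)^{2}N^{2+\delta} \ll h^{1+3\delta/2}D^{15}\ell^{17}.
$$
Any separated set of the points considered in Section~4 is a union of $O(\ell)$
clusters. Its size is therefore
\begin{equation}
\label{eq:final}
\ll h^{1+3\delta/2}D^{15}\ell^{18}.
\end{equation}

Now take the pairs in the theorem, and replace each $P$ by the good point $kP$
from Lemma~\ref{lem:good}(b). This multiplies $\hh(P)$ by $k^{2}$ and does not
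change its degree. We may apply \eqref{eq:final} with $CH$ in place of $H$ and
$C(HD)^{\epsilon}h$ in place of $h$, which also ensures that $\ell \leq h$.

For part~(b), choose one pair for each $j$-invariant. This gives a separated set.

For part~(a), note that $P \mapsto kP$ is at most $16$-to-one, by Mazur's theorem
\cite{Mazur}. An isomorphism of elliptic curves over $\bQ$, defined over $\bC$,
which takes one nontorsion rational point to another is itself defined over
$\bQ$. This is because no non-trivial automorphism fixes a nontorsion point. So
each isomorphism class over $\bC$ arises from a bounded number of pairs, and
choosing one from each class gives a separated set.

In both cases the theorem follows from \eqref{eq:final}, after renaming
$\epsilon$. \qed

\section{Proof of Theorems~\ref{thm:all} and \ref{thm:twists}}

Let $N_{E}$ denote the conductor of $E$.

\begin{lemma}
\label{lem:reg}
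There is an absolute constant $c_{0}>0$ such that, if $E/\bQ$ has analytic rank
one, then $E(\bQ)$ has rank one and a generator $P$ modulo torsion satisfies
$$
\hh(P) \ll H(E)^{1/12}N_{E}^{1/4-c_{0}}.
$$
\end{lemma}

\begin{proof}
By \cite{GZ, Kol}, the rank is one and the Tate--Shafarevich group is finite. The
main theorem of \cite{OA1} states that the full Birch and Swinnerton-Dyer formula
holds whenever the $p^{\infty}$-Selmer group has corank at most one for some
prime $p$. Hence
$$
\hh(P) \ll \left|E(\bQ)_{\rm tors}\right|^{2}\frac{L'(E,1)}{\Omega_{E}}
\ll \frac{L'(E,1)}{\Omega_{E}}.
$$
Integrating $dx/y$ over $x \geq CH(E)^{1/6}$ shows that
$\Omega_{E} \gg H(E)^{-1/12}$.

By \cite[Theorem~1.1]{MV}, there is an absolute constant $c_{0}>0$, which we may
take to be small, such that
$L(E,1+iv) \ll \left(N_{E}(1+|v|)^{2}\right)^{1/4-2c_{0}}$ for real $v$. By the
Phragm\'{e}n--Lindel\"{o}f principle and the functional equation,
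$L(E,s) \ll N_{E}^{1/4-2c_{0}}$ for $|s-1| \leq 1/\log N_{E}$. Cauchy's
inequality gives $L'(E,1) \ll N_{E}^{1/4-c_{0}}$.
\end{proof}

In rank one, the heights of the nontorsion points are non-zero rational multiples
of one another. So a curve is $D$-exceptional if and only if the height of its
generator is algebraic of degree at most $D$. We take $c=c_{0}/20$.

\noindent
$\bullet$ Theorem~\ref{thm:all}

Fix a large $j_{0}$. Discard the curves with $AB=0$, those with $|j(E)|>j_{0}$,
and those for which $d^{2}|A$ and $d^{3}|B$ for some integer $d>j_{0}$. The first
set has density zero. The second corresponds, after scaling, to a plane region
whose area tends to $0$ as $j_{0} \rightarrow \infty$. The third has upper
density $O\left(j_{0}^{-4}\right)$.

The pairs $(A,B)$ with a given $j$-invariant and $AB \neq 0$ have the form
$\left(d^{2}A',d^{3}B'\right)$ with $d \in \bZ$, for one pair of integers
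$(A',B')$. So each $j$-invariant belongs to at most $2j_{0}$ of the remaining
curves. Since $N_{E} \ll H(E)$, Lemma~\ref{lem:reg} allows us to apply
Theorem~\ref{thm:count}(b) with $h \ll H^{1/3-c_{0}}$ and $D=H^{c}$. The number
of remaining $H^{c}$-exceptional curves of analytic rank one is therefore
$$
\ll H^{5/6-5c_{0}/2+16c+\epsilon}=o\left(H^{5/6}\right).
$$
Now let $j_{0} \rightarrow \infty$. \qed

\noindent
$\bullet$ Theorem~\ref{thm:twists}

In all three families $N_{E} \ll \cX^{2}$, and $H(E)^{1/12} \ll \cX^{1/w}$ with
$w=2,4,6$, respectively. By Lemma~\ref{lem:reg} and Theorem~\ref{thm:count}(a),
the number of exceptions is
$$
\ll \cX^{1/w+1/2-2c_{0}+16c+\epsilon} \ll \cX^{1/w+1/2-c}. \qed
$$

\begin{remark}
\label{rem:heegner}
Fix $E$ with $L(E,1) \neq 0$, and twist it by the odd fundamental discriminants
$t<-4$ for which all primes dividing $N_{E}$ split in
$\bQ\left(\sqrt{t}\right)$. If the twist $E_{t}$ has analytic rank one, then the
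Gross--Zagier formula gives a nontorsion point of $E_{t}(\bQ)$ of height
$\ll |t|^{1/2}L'(E_{t},1)$. So for these twists Lemma~\ref{lem:reg} and
Theorem~\ref{thm:twists} hold without \cite{OA1}. By \cite{PP}, the number of
such $|t| \leq \cX$ with analytic rank one is $\gg \cX^{1-\epsilon}$. Thus almost
all the nontorsion Heegner points in this family have irrational height,
independently of \cite{OA1} and \cite{OA2}.
\end{remark}

\section{Sharpness of Results}

Conjecture~\ref{conj} predicts that the sets counted in Theorem~\ref{thm:count}
are empty, and it remains open. We do not obtain transcendence, since our bound
depends on $D$. Nor do we identify any particular curve for which the heights are
irrational.

A single point with algebraic height has $\gg h^{1/2}$ multiples of height at
most $h$. So any exponent less than $1/2$ in Theorem~\ref{thm:count}(a), in place
of our $1+\epsilon$, would prove the conjecture.

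For Theorem~\ref{thm:all} and for quadratic twists, the exponents $5/2$ and $1$
are exactly those at which the convexity bound for $L'(E,1)$ stops being enough.
That bound gives $h=H^{1/3+\epsilon}$ and $h=\cX^{1+\epsilon}$, and then
Theorem~\ref{thm:count} returns only the size of the family. This is why we
needed both the periodicity of $\theta$ in Section~4 and subconvexity in
Section~8. The Lindel\"{o}f hypothesis would reduce the number of $1$-exceptional
twists of analytic rank one to $O\left(\cX^{1/w+\epsilon}\right)$.

\begin{thebibliography}{99}

\bibitem{Andre1}
Y. Andr\'{e}, \emph{$G$-Functions and Geometry}, Aspects of Math. E13, Vieweg, 1989.

\bibitem{Andre2}
Y. Andr\'{e}, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem
of the fixed part}, Compositio Math. 82 (1992), 1--24.

\bibitem{Ber1}
D. Bertrand, \emph{Valeurs de fonctions th\^{e}ta et hauteurs $p$-adiques},
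S\'{e}minaire de Th\'{e}orie des Nombres, Paris 1980--81, Progr. Math. 22,
Birkh\"{a}user, 1982.

\bibitem{Ber2}
D. Bertrand, \emph{Minimal heights and polarizations on group varieties},
Duke Math. J. 80 (1995), 223--250.

\bibitem{Ber3}
D. Bertrand, \emph{Transcendence problems related to heights}, lecture slides,
Fields Institute, February 2017.

\bibitem{BS}
M. Bhargava, C. Skinner, \emph{A positive proportion of elliptic curves over $\bQ$
have rank one}, J. Ramanujan Math. Soc. 29 (2014), 221--242.

\bibitem{Bin}
G. Binyamini, \emph{Point counting for foliations over number fields},
Forum Math. Pi 10 (2022).

\bibitem{Bom}
E. Bombieri, \emph{Algebraic values of meromorphic maps},
Invent. Math. 10 (1970), 267--287.

\bibitem{Chud}
G. V. Chudnovsky, \emph{On some applications of diophantine approximations},
Proc. Nat. Acad. Sci. USA 81 (1984), 1926--1930.

\bibitem{Falt}
G. Faltings, \emph{Diophantine approximation on abelian varieties},
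Ann. of Math. 133 (1991), 549--576.

\bibitem{GZ}
B. Gross, D. Zagier, \emph{Heegner points and derivatives of $L$-series},
Invent. Math. 84 (1986), 225--320.

\bibitem{Ked}
K. S. Kedlaya, \emph{Counting points on hyperelliptic curves using
Monsky--Washnitzer cohomology}, J. Ramanujan Math. Soc. 16 (2001), 323--338.

\bibitem{Kol}
V. A. Kolyvagin, \emph{Euler systems}, The Grothendieck Festschrift II,
Progr. Math. 87, Birkh\"{a}user, 1990, 435--483.

\bibitem{Masser}
D. Masser, \emph{Rational values of the Riemann zeta function},
J. Number Theory 131 (2011), 2037--2046.

\bibitem{Mazur}
B. Mazur, \emph{Modular curves and the Eisenstein ideal},
Publ. Math. IH\'{E}S 47 (1977), 33--186.

\bibitem{MV}
P. Michel, A. Venkatesh, \emph{The subconvexity problem for ${\rm GL}_{2}$},
Publ. Math. IH\'{E}S 111 (2010), 171--271.

\bibitem{Nguyen}
K. D. Nguyen, \emph{Transcendence of polynomial canonical heights},
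Math. Ann. 387 (2023).

\bibitem{OA1}
OpenAI, \emph{Exact Birch--Swinnerton-Dyer formula from low Selmer corank},
preprint, October 2026, \verb+github.com/openai/math+.

\bibitem{OA2}
OpenAI, \emph{Goldfeld's analytic density conjecture and the $2$-converse for
elliptic curves}, preprint, September 2026, \verb+github.com/openai/math+.

\bibitem{PP}
A. Perelli, J. Pomyka{\l}a, \emph{Averages of twisted elliptic $L$-functions},
Acta Arith. 80 (1997), 149--163.

\bibitem{Phil}
P. Philippon, \emph{Lemmes de z\'{e}ros dans les groupes alg\'{e}briques
commutatifs}, Bull. Soc. Math. France 114 (1986), 355--383.

\bibitem{Silv}
J. H. Silverman, \emph{Advanced Topics in the Arithmetic of Elliptic Curves},
Graduate Texts in Math. 151, Springer, 1994.

\bibitem{Smith}
A. Smith, \emph{The Birch and Swinnerton-Dyer conjecture implies Goldfeld's
conjecture}, preprint, 2025.

\bibitem{VY}
P. Voutier, M. Yabuta, \emph{Lang's conjecture and sharp height estimates for the
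elliptic curves $y^{2}=x^{3}+ax$}, Int. J. Number Theory 9 (2013), 1141--1170.

\bibitem{Wald}
M. Waldschmidt, \emph{Transcendance et exponentielles en plusieurs variables},
Invent. Math. 63 (1981), 97--127.

\bibitem{Wei}
K. Weierstrass, \emph{Zur Theorie der elliptischen Functionen} (1882),
Mathematische Werke II, 245--255.

\end{thebibliography}

\end{document}
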